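\documentclass{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Vortex-Free Ground States and a Stable Gap for the Kitaev Honeycomb Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every ground state of Kitaev's honeycomb model on a large even torus is vortex-free, and that each vortex costs a fixed amount of energy. This holds for all positive couplings, without reflection symmetry, and in the presence of a weak three-spin term. In the non-Abelian phase we obtain three low-lying states below a gap that is uniform in the volume. The gap survives every sufficiently weak finite-range perturbation.
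\end{abstract}

\maketitle

\section{Introduction}
This paper determines the ground states of Kitaev's honeycomb model \cite{K}. We define its Hamiltonian $H$ in \S\ref{s:ham}, with arbitrary couplings $J_1,J_2,J_3>0$ and a three-spin term of strength $\kappa$. The main result, Theorem~\ref{t:main} of \S\ref{s:main}, is the inequality
\begin{equation}
H-E_0\;\geqslant\;\Delta\sum_p n_p\,,
\end{equation}
valid for small $\kappa$ on large even tori. Here $E_0$ is the ground state energy, $n_p$ projects onto a vortex at the hexagon $p$, and $\Delta>0$ is independent of the volume. We deduce the spectral gap in \S\ref{s:gap} and prove its stability in \S\ref{s:stab}.

Kitaev reduced the model to free Majoranas in a static $\mathbb Z_2$ gauge field. His solution requires that the vortex-free field minimize the energy, and for this he appealed to Lieb's theorem \cite{L}. That theorem needs a mirror symmetry, which exists only when two couplings are equal. It also excludes the three-spin term that produces the non-Abelian phase. In the remaining cases the evidence has, to our knowledge, been numerical or perturbative. Chesi, Jaffe, Loss, and Pedrocchi \cite{CJLP} raised the question of vortex-free ground states without reflection symmetry, and studied it for ladders.

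We start from reflection positivity for Majoranas, as developed by Jaffe and Pedrocchi \cite{JP}. Their reflection bound compares a system that need not be symmetric with its two mirror doubles. For the honeycomb model the doubles have the wrong couplings. However the transfer matrix of a row turns out to be normal, so the comparison loses nothing. We then bound the defect in the Schwarz inequality from below by the number of vortices. The three-spin term destroys reflection positivity. We treat it at a fixed temperature, and reach zero temperature using the positivity of the local entropy.

Multiple reflection bounds go back to work such as \cite{FILS}, and Macris and Nachtergaele \cite{MN} simplified Lieb's argument. Goller and Porta \cite{GP} proved an extensive cost for flux defects on the square lattice. Bachmann, Goller, and Porta \cite{BGP} recently extended that method to a weakly interacting gauged Chern insulator. These works use reflection-symmetric models. Stability of the gap is known for commuting and frustration-free models with local topological order \cite{BHM,MZ}, and for free fermions \cite{H,DS}. Our proof follows the scheme of \cite{MZ,DS}, with a new relative bound that allows the perturbation to create vortices in a chiral phase.

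We do not construct the braiding of the vortices. Nor do we treat a Zeeman field applied to the gapless phase at $\kappa=0$, as the perturbations in \S\ref{s:stab} must be small depending on $\kappa$.

\section{Definitions and Basic Properties}
Let $L$ be even. Each cell $x\in(\mathbb Z/L\mathbb Z)^2$ contains a black site $(x,\bullet)$ and a white site $(x,\circ)$. A link of type $\alpha\in\{1,2,3\}$ joins $(x,\bullet)$ to $(x+d_\alpha,\circ)$, where
\[
d_1=(0,0)\,,\qquad d_2=(1,0)\,,\qquad d_3=(0,1)\,.
\]
Contracting the links of type 1 gives a square lattice whose squares are the hexagons. We label a hexagon by its lower left cell. Distances are $\ell^\infty$ distances between cells, and $B_r(x)$ is the box of radius $r$ about $x$.

Each site $i$ carries a spin $\frac12$. Following \cite{K}, introduce Majoranas $b_i^1,b_i^2,b_i^3,c_i$, and represent the Pauli matrices by $\sigma_i^\alpha=ib_i^\alpha c_i$ on the subspace where every $D_i=b_i^1b_i^2b_i^3c_i$ equals $1$. For a link $ij$ of type $\alpha$, set
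\begin{equation}
u_{ij}=ib_i^\alpha b_j^\alpha=-u_{ji}\,,\qquad
K_{ij}=\sigma_i^\alpha\sigma_j^\alpha=-iu_{ij}c_ic_j\,.
\end{equation}
The $u_{ij}$ commute and have eigenvalues $\pm1$. We call a choice $u$ of eigenvalues a \emph{configuration}. The gauge transformation $D_i$ changes the sign of the three links at $i$. The \emph{standard} configuration has $u_{ij}=1$ whenever $i$ is black.

Let $W_p$ be the product of the $u_{ij}$ around the hexagon $p$, with $i$ black. Put $n_p=\frac12(1-W_p)$, and let $N(u)=\sum_pn_p$ be the number of vortices. On a box that contains no vortex and does not wrap around the torus, $u$ is gauge equivalent to the standard configuration.

The spin space is a direct sum, over gauge classes of configurations, of spaces $\mathcal H_u$ \cite{K}. Each $\mathcal H_u$ is one of the two parity eigenspaces in the $2^{L^2}$-dimensional representation of the $c_i$. The constraint $\prod_iD_i=1$ determines which one.

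\section{Hamiltonians}\label{s:ham}
The honeycomb Hamiltonian is
\begin{equation}
H=-\sum_{\alpha}J_\alpha\sum_{ij\text{ of type }\alpha}K_{ij}
-\kappa\sum_{ilj}\sigma_i^\alpha\sigma_l^\gamma\sigma_j^\beta\,.
\end{equation}
The last sum runs over unoriented paths $ilj$ of two links, with types $\alpha$ and $\beta$, and $\gamma$ is the third type.

\smallskip
\noindent\textbf{Assumptions on the Couplings:} We fix $J_1,J_2,J_3>0$ and take $|\kappa|\leqslant1$. Through \S\ref{s:main}, the positive constants $C,c$ depend only on the $J_\alpha$.

\smallskip
On $\mathcal H_u$ the Hamiltonian acts as $H_u=\frac12\sum_{i,j}(h_u)_{ij}c_ic_j$. The matrix $h_u$ is Hermitian and imaginary. Its nonzero entries are $iJ_\alpha u_{ij}$ for links, and $-i\kappa\,\epsilon_{\alpha\beta\gamma}u_{il}u_{lj}$ for paths. For $\phi$ in the positive spectral subspace of $h_u$, the operators $a(\phi)=2^{-1/2}\sum_i\overline{\phi_i}\,c_i$ are annihilation operators. With $d\Gamma$ denoting second quantization on that subspace,
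\begin{equation}\label{e:Hu}
H_u=E(u)+2\,d\Gamma(h_u)\,,\qquad E(u)=-\tfrac12\Tr|h_u|\,.
\end{equation}

There are four vortex-free gauge classes, labeled by twists $\eta\in\{0,1\}^2$. They arise from the standard configuration by changing the sign of a seam of type 2 links, a seam of type 3 links, or both. In these classes $h_u$ decomposes into blocks
\begin{equation}\label{e:bloch}
\hat h(k)=\begin{pmatrix}g&if\\-i\bar f&-g\end{pmatrix},\qquad
\begin{aligned}
f&=J_1+J_2e^{ik_1}+J_3e^{ik_2}\,,\\
g&=2\kappa\,(\sin k_1+\sin(k_2-k_1)-\sin k_2)\,,
\end{aligned}
\end{equation}
where $k\in\frac{2\pi}L(\mathbb Z^2+\eta/2)$. The eigenvalues are $\pm\eps(k)$, with $\eps^2=|f|^2+g^2$.

The following parity count is known \cite{K,PCL}. We include a proof for our geometry.

\begin{prop}[\bf Physical States]\label{p:parity}
Let $u$ be vortex-free. If $\eta\neq0$, then $\mathcal H_u$ contains a state of energy $E(u)$. If $\eta=0$ and $\eps>0$, it contains such a state exactly when
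\begin{equation}\label{e:sign}
(J_1+J_2-J_3)(J_1-J_2+J_3)(J_1-J_2-J_3)>0\,.
\end{equation}
\end{prop}

\begin{proof}
Let $\Theta_\alpha$ be the product of all $K_{ij}$ of type $\alpha$. Then $\Theta_1\Theta_2\Theta_3=\prod_i\sigma_i^1\sigma_i^2\sigma_i^3=i^{2L^2}=1$. The links of types 2 and 3 form $L$ disjoint closed chains, which are translates of each other. Each chain contributes to $\Theta_2\Theta_3$ a fixed sign times the product of its $u_{ij}$. Without vortices these contributions agree. As $L$ is even, $\Theta_2\Theta_3=1$, and so $\Theta_1=1$ on $\mathcal H_u$. Thus $\mathcal H_u$ has the parity of the ground state for $J_2=J_3=\kappa=0$.

If $h_u$ has a kernel, both parities occur at energy $E(u)$. Otherwise consider a pair $k\neq-k$. Deform $\hat h(k)$ through nonzero traceless Hermitian matrices to its value at $J_2=J_3=\kappa=0$, keeping $\hat h(-k)=-\overline{\hat h(k)}$. The parity of the ground state does not change. Momenta with $k=-k$ occur only for $\eta=0$, and lie in $\{0,\pi\}^2$. There $g=0$ and $f$ is real, and each negative value of $f$ reverses the parity. This gives \eqref{e:sign}.
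\end{proof}

\section{Locality}
For $0<T\leqslant1$, define
\[
\varphi_T(\lambda)=\tfrac T2\log\bigl(2\cosh(\lambda/T)\bigr)\,,\qquad S_T=\partial_T\varphi_T\,.
\]
The entropy $S_T(\lambda)$ is a decreasing function of $|\lambda|/T$, and $0\leqslant S_T\leqslant Ce^{-|\lambda|/T}$. The free energy $\F_T(u)=-\Tr\varphi_T(h_u)$ satisfies
\begin{equation}\label{e:EF}
E(u)=\F_T(u)+\int_0^T\Tr S_\tau(h_u)\,d\tau\,.
\end{equation}
Let $h_*$ be the matrix of the standard configuration on the infinite lattice. For even $q$ one has $q(h_*)_{ii}=\int q(\eps(k))\,dk$, where $dk$ is normalized. Define $E^*$ and $\F^*_T$ by replacing each $\Tr q(h_u)$ with $2L^2q(h_*)_{ii}$. They obey the analog of \eqref{e:EF}.

\begin{prop}[\bf Locality]\label{p:loc}
Let $u,u'$ be configurations on tori or on the infinite lattice. Suppose they are gauge equivalent on boxes of radius $\rho$ about corresponding sites $i,i'$. For $q=\varphi_T$, $S_T$, or $\varphi_T'$,
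\begin{equation}\label{e:loc}
|q(h_u)_{ii}-q(h_{u'})_{i'i'}|\leqslant CT^{-1}e^{-cT\rho}\,.
\end{equation}
The same bound holds for the diagonal entries of $q(h)\,\partial_\kappa h$. Moreover
\begin{equation}\label{e:dos}
S_T(h_*)_{ii}\leqslant CT^{3/2}\,.
\end{equation}
\end{prop}

\begin{proof}
Each $q$ is analytic for $|\mathrm{Im}\,\lambda|\leqslant T$, and bounded on bounded parts of this strip, uniformly in $T$. By Bernstein's theorem \cite[Theorem~8.2]{Tr}, some polynomial of degree $n$ approximates $q$ to within $CT^{-1}e^{-cTn}$ on an interval containing all the spectra. The matrices $h$ and $\partial_\kappa h$ have range one, and diagonal entries are gauge invariant. So these entries agree for polynomials of degree at most $\rho-3$. This proves the first two claims.

Let $a(k_1)=|J_1+J_2e^{ik_1}|$. If $|f|\leqslant t\leqslant 1$, then $|a(k_1)-J_3|\leqslant t$. Since $a^2$ is a nonconstant affine function of $\cos k_1$, this confines $k_1$ to a set of measure $Ct^{1/2}$. For each $k_1$, the admissible $k_2$ have measure at most $Ct$. Hence $\{\eps\leqslant t\}\subset\{|f|\leqslant t\}$ has measure at most $Ct^{3/2}$, and \eqref{e:dos} follows.
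\end{proof}

Let $\rho(i)$ be the largest radius, at most $L/3$, for which the box about $i$ contains no vortex. Summing over the vortices, and bounding $L^2e^{-bL/3}$ separately, gives
\begin{equation}\label{e:sum}
\sum_ie^{-b\rho(i)}\leqslant C\,(N(u)+1)\,b^{-2}\,,\qquad 0<b\leqslant1\,.
\end{equation}

\section{Reflection Positivity}\label{s:rp}
In this section $\kappa=0$, and $A_u=-ih_u$ is real and antisymmetric.

Cut the lattice through a layer of type 3 links. In a suitable gauge the coupling across the cut is $iJ_3\sum c_i\vartheta(c_i)$, where $\vartheta$ is the reflection. The reflection bound of \cite{JP} then reads
\begin{equation}\label{e:JP}
\Tr e^{-H_u/T}\leqslant\bigl(\Tr e^{-H^-/T}\bigr)^{1/2}\bigl(\Tr e^{-H^+/T}\bigr)^{1/2}\,,
\end{equation}
where $H^\pm$ is one half joined to its mirror image. This is a Schwarz inequality: expansion in the monomials that cross the cut turns each half into a vector.

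Here the traces factor over frequencies $\omega>0$ into determinants $\det(\omega+A_u)$, and the vectors are explicit. For a cut through $M$ links, an open half defines the wedge product of the $M$ independent boundary values of solutions of $(\omega+A_u)v=0$. Its squared norm is, up to normalization, the determinant of the mirror double. We work directly in this Hilbert space $\wedge^M\mathbb C^{2M}$, and keep the defect in the Schwarz inequality.

\begin{prop}[\bf Reflection Bound]\label{p:rp}
There is a continuous function $\mathfrak c(\omega)>0$, depending only on the $J_\alpha$, with the following property. Let $u^M$ be the periodic extension of $u$ to the torus of side $M\in2L\mathbb N$. Then for $\omega>0$,
\begin{equation}\label{e:rp}
\limsup_{M\to\infty}\frac{\log\det(\omega+A_{u^M})}{M^2}
\leqslant\int\log(\omega^2+|f|^2)\,dk-\mathfrak c(\omega)\frac{N(u)}{L^2}\,.
\end{equation}
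\end{prop}

\begin{proof}
Assume first that $J_1\neq J_2$. The links of types 1 and 2 form $M$ closed rows. The product of the $u_{ij}$ along a row, with $i$ black, is $1$, since each link of the original row occurs an even number of times. We can therefore choose a gauge in which all these links are standard.

Let $U_j$ be the diagonal matrix of the signs of the type 3 links from row $j$ to row $j+1$. The number $n(U_j)$ of cyclic sign changes in $U_j$ equals the number of vortices between these rows. Delete the links from row $M$ to row $1$. As $\|(\omega+A)^{-1}\|\leqslant1/\omega$ for real antisymmetric $A$, this changes the logarithm of the determinant by at most $CM/\omega$. Call the resulting matrix $A$.

Let $\phi_j,\psi_j\in\mathbb C^M$ be the black and white components of $v$ in row $j$. Let $F=J_1+J_2\mathsf S$, where $\mathsf S$ is the cyclic shift. The equation $(\omega+A)v=0$ becomes
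\begin{equation}\label{e:rec}
\omega\psi_j-F^{\mathsf T}\phi_j-J_3U_{j-1}\phi_{j-1}=0\,,\qquad
\omega\phi_j+F\psi_j+J_3U_j\psi_{j+1}=0\,,
\end{equation}
with $\phi_0=\psi_{M+1}=0$. The matrix $F$ is an invertible circulant. So $F=Ra$, where $R$ is orthogonal, $a>0$ has symbol $a(k_1)$, and the two commute. Solving \eqref{e:rec} gives
\begin{equation}\label{e:t}
\begin{pmatrix}\phi_j\\U_j\psi_{j+1}\end{pmatrix}
=-R\,t\begin{pmatrix}U_{j-1}\phi_{j-1}\\\psi_j\end{pmatrix},\qquad
t=\frac1{J_3a}\begin{pmatrix}J_3^2&-\omega J_3\\-\omega J_3&\omega^2+a^2\end{pmatrix}.
\end{equation}
Here and below $R$ and $U_j$ act on both components. The matrix $t$ is positive and commutes with $R$. Thus the lack of mirror symmetry resides entirely in an orthogonal factor.

At momentum $k_1$, the eigenvalues of $t$ are $e^{\pm\lambda}$, where
\[
2\cosh\lambda=\frac{\omega^2+a^2+J_3^2}{J_3a}\,,\qquad
\lambda\geqslant\lambda_0:=\mathrm{arsinh}(\omega/J_3)\,.
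\]
The mean of $\log(2\cosh\lambda+2\cos\theta)$ over $\theta$ is $\lambda$, so
\begin{equation}\label{e:mean}
\log(J_3a)+\lambda=\int\log(\omega^2+|f(k_1,k_2)|^2)\,dk_2\,.
\end{equation}
Put $X=\log t$. Let $Q_0$ be its positive spectral projection, of rank $M$, and let $\Lambda=\Tr Q_0X=\sum_{k_1}\lambda$.

Eliminate $\phi_1,\psi_2,\ldots,\phi_M$ in turn from all but the last of the equations \eqref{e:rec}, as in \cite{Mo}. The pivots are $-F^{\mathsf T}$ and $J_3U_j$. The remaining block is $-J_3Y$, where $Y$ is the lower right $M\times M$ block of
\[
\mathcal T=(-Rt)\,U_{M-1}\,(-Rt)\cdots U_1\,(-Rt)\,.
\]
Hence $\det(\omega+A)=\det(J_3a)^M|\det Y|$. Now use $|\det Y|\leqslant\|\wedge^M\mathcal T\|$, write $Rt=t^{1/2}Rt^{1/2}$, and note that $\|\wedge^Mt^{1/2}\|^2=e^\Lambda$. We obtain
\begin{equation}\label{e:multi}
\det(\omega+A)\leqslant\det(J_3a)^M\,e^{\Lambda}\prod_{j=1}^{M-1}\bigl\|\wedge^M(t^{1/2}U_jt^{1/2})\bigr\|\,.
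\end{equation}
This is the iterated form of \eqref{e:JP} at frequency $\omega$.

\begin{lem}\label{l:defect}
Let $U$ be a diagonal matrix of signs, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. Then
\begin{equation}
\log\bigl\|\wedge^M(t^{1/2}Ut^{1/2})\bigr\|\leqslant\Lambda-\frac{\lambda_0}{4(1+\lambda_0)}\,\|Q_0-UQ_0U\|_2^2\,.
\end{equation}
\end{lem}

\begin{proof}
The norm equals $|\det(\xi_2^*t^{1/2}Ut^{1/2}\xi_1)|$ for suitable isometries $\xi_1,\xi_2:\mathbb C^M\to\mathbb C^{2M}$. Write $t^{1/2}\xi_m=\zeta_mG_m$, with $\zeta_m$ an isometry, and put $Q_m=\zeta_m\zeta_m^*$. Since $G_m^*\zeta_m^*t^{-1}\zeta_mG_m=I$, operator concavity of the logarithm gives
\[
2\log|\det G_m|=-\log\det(\zeta_m^*e^{-X}\zeta_m)\leqslant\Tr Q_mX\,.
\]
Comparing diagonal blocks with respect to $Q_0$, we find
\[
\Tr(Q_0-Q_m)X=\Tr|X|(Q_0-Q_m)^2\geqslant\lambda_0\|Q_0-Q_m\|_2^2\,.
\]
Finally $\log z\leqslant z-1$ implies
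\[
2\log|\det(\zeta_2^*U\zeta_1)|\leqslant\Tr(Q_1UQ_2U)-M=-\tfrac12\|Q_1-UQ_2U\|_2^2\,.
\]
The logarithm of the norm is therefore at most
\[
\Lambda-\tfrac{\lambda_0}2\|Q_0-Q_1\|_2^2-\tfrac14\|Q_1-UQ_2U\|_2^2-\tfrac{\lambda_0}2\|Q_2-Q_0\|_2^2\,.
\]
The three distances sum to at least $\|Q_0-UQ_0U\|_2$. The Schwarz inequality finishes the proof.
\end{proof}

\noindent{\it Completion of the proof of Proposition \ref{p:rp}.}
The lower right block of $Q_0$ is the circulant with symbol
\[
q(k_1)=\frac12+\frac{z}{2\sqrt{z^2+4\omega^2J_3^2}}\,,\qquad z=\omega^2+a(k_1)^2-J_3^2\,.
\]
Its nearest-neighbor entry is $q_M=M^{-1}\sum_{k_1}q(k_1)\cos k_1$. Each sign change of $U$ gives two entries $-q_M$ in $UQ_0U$. Hence $\|Q_0-UQ_0U\|_2^2\geqslant8q_M^2\,n(U)$. Combining this with \eqref{e:mean}, \eqref{e:multi}, and Lemma~\ref{l:defect},
\[
\log\det(\omega+A_{u^M})\leqslant M\sum_{k_1}\int\log(\omega^2+|f|^2)\,dk_2
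-\frac{2\lambda_0q_M^2}{1+\lambda_0}\bigl(N(u^M)-M\bigr)+\frac{CM}{\omega}\,.
\]
By continuity this also holds for $J_1=J_2$. As $q$ is a strictly increasing function of $\cos k_1$, the limit $q_\infty=\int q\cos k_1\,dk_1$ is positive. Since $N(u^M)=N(u)M^2/L^2$, we obtain \eqref{e:rp} with $\mathfrak c=2\lambda_0q_\infty^2/(1+\lambda_0)$.
\end{proof}

\section{The Main Result}\label{s:main}
We now restore $\kappa$ and pass to zero temperature.

\begin{thm}[\bf Vortex Gap]\label{t:main}
For all $J_1,J_2,J_3>0$ there are positive $\kappa_0,\Delta,L_0$ such that, for $|\kappa|\leqslant\kappa_0$ and even $L\geqslant L_0$,
\begin{equation}\label{e:main}
E(u)\geqslant E_0+\Delta\,N(u)\qquad\text{whenever }N(u)\geqslant1\,.
\end{equation}
In particular $H-E_0\geqslant\Delta\sum_pn_p$, and every ground state is vortex-free.
\end{thm}

\noindent\textbf{Remark:} The theorem includes the gapless phase at $\kappa=0$ and the phase boundaries.

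\begin{proof}
Write $N=N(u)$. We first treat the free energy and then the entropy term in \eqref{e:EF}.

\begin{lem}\label{l:free}
There is $c_0>0$ such that for $0<T\leqslant1/\pi$,
\begin{equation}
\F_T(u)-\F_T^*\geqslant c_0N-C|\kappa|T^{-3}(N+1)-CL^2T^{-1}e^{-cTL}\,.
\end{equation}
\end{lem}

\begin{proof}
Take $\kappa=0$ first. With $\omega_n=(n+\frac12)\pi T$, one has
\[
\log\cosh(\lambda/T)=\sum_{n\geqslant0}\log(1+\lambda^2/\omega_n^2)\,.
\]
Also $\det(\omega^2+h_u^2)=\det(\omega+A_u)^2$. The $n$th term contributes at most $C/\omega_n^2$ per site, so we may sum \eqref{e:rp} over $n$. This gives
\[
\liminf_{M\to\infty}\frac{L^2}{M^2}\F_T(u^M)-\F_T^*\geqslant N\,T\sum_n\mathfrak c(\omega_n)\geqslant c_0N\,,
\]
where $c_0=(2\pi)^{-1}\min_{[1,2]}\mathfrak c$. The configurations $u$ and $u^M$ agree on boxes of radius $L/3$. By \eqref{e:loc}, replacing $L^2M^{-2}\F_T(u^M)$ by $\F_T(u)$ costs at most $CL^2T^{-1}e^{-cTL}$.

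Next, $\partial_\kappa\F_T(u)=-\sum_i(\varphi_T'(h_u)\partial_\kappa h_u)_{ii}$, and the same formula with $h_*$ gives $\partial_\kappa\F_T^*$. By Proposition~\ref{p:loc} and \eqref{e:sum}, the two derivatives differ by at most $CT^{-3}(N+1)$. Integrate in $\kappa$.
\end{proof}

\begin{lem}\label{l:entropy}
For $0<T\leqslant1$,
\begin{equation}
E(u)-E^*\geqslant\F_T(u)-\F_T^*-CT^{1/4}(N+1)\,.
\end{equation}
\end{lem}

\begin{proof}
The local entropy $S_\tau(h_u)_{ii}$ is nonnegative. Hence \eqref{e:loc} and \eqref{e:dos} imply
\[
S_\tau(h_*)_{ii}-S_\tau(h_u)_{ii}\leqslant C\min\{\tau^{3/2},\,\tau^{-1}e^{-c\tau\rho(i)}\}
\leqslant C\tau^{5/4}e^{-c\tau\rho(i)/10}\,.
\]
The last step takes the geometric mean with weights $\frac9{10}$ and $\frac1{10}$. By \eqref{e:sum}, the sum over $i$ is at most $C\tau^{-3/4}(N+1)$. Insert this in \eqref{e:EF}.
\end{proof}

\noindent{\it Completion of the proof of Theorem \ref{t:main}.}
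Choose $T$, and then $\kappa_0$, so that each of the two errors proportional to $N+1$ is at most $c_0(N+1)/16$. For large $L$ and $N\geqslant1$, the lemmas give $E(u)\geqslant E^*+c_0N/2$.

It remains to bound $E_0$. Take $u$ vortex-free with $\eta\neq0$, so that $E_0\leqslant E(u)$ by Proposition~\ref{p:parity}. Use \eqref{e:EF} at temperature $T'=L^{-9/10}$. The errors in \eqref{e:loc} then sum to $o(1)$. Since $\F^*_{T'}\leqslant E^*$ and $S_\tau\leqslant S_{T'}$ for $\tau\leqslant T'$, we get
\[
E(u)\leqslant E^*+CL^2T'^{\,5/2}+o(1)=E^*+o(1)\,.
\]
Thus \eqref{e:main} holds with $\Delta=c_0/4$.
\end{proof}

\section{The Spectral Gap}\label{s:gap}
From now on constants may also depend on $\kappa$. We consider the two gapped phases of \cite{K}.
\begin{enumerate}
\item[(A)] One coupling exceeds the sum of the other two, and $|\kappa|\leqslant\kappa_0$. Put $\nu=4$.
\item[(B)] The couplings obey the strict triangle inequalities, and $0<|\kappa|\leqslant\kappa_0$. Put $\nu=3$. This is the non-Abelian phase.
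\end{enumerate}

\begin{thm}[\bf Spectral Gap]\label{t:gap}
In cases (A) and (B) there is $\gamma>0$ such that, for all large even $L$, the $\nu$ lowest eigenvalues of $H$ lie within $Ce^{-cL}$ of $E_0$, and all others are at least $E_0+\gamma$.
\end{thm}

\begin{proof}
In case (A), $f$ has no zeros. In case (B), at a zero of $f$ its three terms form a nondegenerate triangle. The three terms of $g$ in \eqref{e:bloch} are proportional to the sines of the oriented exterior angles. These have the same sign, so $g\neq0$. In both cases $\eps_0=\min\eps>0$.

It follows that $\eps$ is analytic, and its Riemann sums converge exponentially. So $|E(u)-E^*|\leqslant Ce^{-cL}$ in the four vortex-free classes. Condition \eqref{e:sign} holds in case (A) and fails in case (B). By Proposition~\ref{p:parity}, exactly $\nu$ of the four Majorana ground states are physical. Every other vortex-free state costs at least $2\eps_0$ by \eqref{e:Hu}, and Theorem~\ref{t:main} covers the other classes. Take $\gamma=\min\{\Delta,\eps_0\}$.
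\end{proof}

\section{Stability Bounds}\label{s:stab}
Fix a range $r_0$. Let $V=\sum_xv_x$, where $v_x$ is any self-adjoint spin operator supported in $B_{r_0}(x)$ with $\|v_x\|\leqslant1$. Examples are a Zeeman field, a Heisenberg exchange, and disorder in the couplings.

\begin{thm}[\bf Stability]\label{t:stab}
In cases (A) and (B) there are positive $s_0,L_1$, independent of $V$, such that the following holds for $|s|\leqslant s_0$ and even $L\geqslant L_1$. The $\nu$ lowest eigenvalues of $H+sV$ are separated from the others by at least $\gamma/2$. For every $k$ they differ from each other by at most $C_kL^{-k}$, and their spectral projection $P(s)$ obeys
\begin{equation}\label{e:tqo}
\min_{z\in\mathbb C}\|P(s)OP(s)-zP(s)\|\leqslant C_kL^{-k}\|O\|
\end{equation}
for all $O$ supported in a box of radius $L/40$.
\end{thm}

\begin{proof}
Write $P=P(0)$. We introduce an operator that counts excitations near $x$. Choose a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ below $\eps_0/2$ and $\chi=1$ above $\eps_0$. Polynomials of degree $n$ approximate $\chi$ to within $C_kn^{-k}$ on bounded intervals. So the kernel of $\chi_u=\chi(h_u)$ decays faster than any power, uniformly in $u$ and $L$.

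Let $\delta_i$ be the unit vector at $i$, and put $a_i=a(\chi_u\delta_i)$ and $w_x(y)=(1+|y-x|)^{-48}$. On $\mathcal H_u$ define
\begin{equation}
\N_x=\sum_pw_x(p)\,n_p+\sum_iw_x(i)\,a_i^*a_i=\sum_pw_x(p)\,n_p+d\Gamma(\chi_uw_x\chi_u)\,.
\end{equation}
This is even and gauge covariant, so it defines an operator on the spin space. It satisfies $0\leqslant\N_x\leqslant C$ and $\N_xP=0$.

\begin{lem}\label{l:N}
One has $\sum_x\N_x^{1/16}\leqslant C(H-E_0)$.
\end{lem}

\begin{proof}
Put $\theta=1/16$ and $M_x=\chi_uw_x\chi_u$. In an eigenbasis of $M_x$, the operator $\N_x$ is a positive combination of commuting projections. Subadditivity of $z\mapsto z^\theta$ gives
\[
\N_x^\theta\leqslant\sum_pw_x(p)^\theta n_p+d\Gamma(M_x^\theta)\,.
\]
The Schur test gives $\|w_x^{1/2}\chi_uw_x^{-1/2}\|\leqslant C$. Hence $M_x\leqslant Cw_x$, and $M_x^\theta\leqslant Cw_x^\theta$ by operator monotonicity. The weights $w_x^\theta$ are summable over $x$. Also $M_x$ is supported on the subspace where $h_u\geqslant\eps_0/2$. Therefore
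\[
\sum_x\N_x^\theta\leqslant C\bigl(N(u)+H_u-E(u)\bigr)\,.
\]
For $N(u)\geqslant1$, apply \eqref{e:main}. For $N(u)=0$, we have $E(u)\geqslant E_0-Ce^{-cL}$. This error is absorbed on the range of $I-P$, where $H-E_0\geqslant\gamma$. On the range of $P$ the left side vanishes.
\end{proof}

\begin{lem}\label{l:tqo}
Let $O$ be supported in $B_r(x)$, with $2\leqslant r\leqslant L/20$. There is a number $\langle O\rangle_0$, with $|\langle O\rangle_0|\leqslant\|O\|$ and real if $O=O^*$, such that for all unit vectors $\Psi$ and all $k$,
\begin{equation}
|\langle\Psi,O\Psi\rangle-\langle O\rangle_0|\leqslant\|O\|\bigl(Cr^{25}\langle\Psi,\N_x\Psi\rangle^{1/2}+C_kr^{-k}\bigr)\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\Pi$ project onto the states without vortices in $B_{5r}(x)$. Then $\|(I-\Pi)\Psi\|^2\leqslant Cr^{48}\langle\Psi,\N_x\Psi\rangle$, and $\Pi$ commutes with $\N_x$. So we may assume $\Pi\Psi=\Psi$. We may then replace $O$ by its average $\bar O$ under conjugation by the group generated by the $W_p$. This keeps exactly the Pauli strings in $O$ that commute with all $W_p$.

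Such a string changes the sign of $u$ on a set of links that touch $B_r(x)$. That set meets every hexagon an even number of times, so it is the edge boundary of a set of sites in $B_r(x)$. Multiply the string by the $D_i$ at these sites. The result commutes with every $u_{ij}$, and is thus a monomial in the $u_{ij}$ and $c_i$ of the box, even in the $c_i$.

It follows that $\bar O$ preserves each $\mathcal H_u$. In each class that occurs in $\Psi$, choose a gauge that is standard on $B_{4r}(x)$. Then $\bar O$ acts as one fixed even polynomial $O_1$ in the $c_i$ of $B_r(x)$. Conjugation by a Majorana outside the box exchanges the two parities, so $\|O_1\|\leqslant\|O\|$. By the Schwarz inequality for the sum over classes, it suffices to treat $\Psi\in\mathcal H_u$.

Let $h_1$ be the matrix of the standard configuration on the torus. Let $\Omega$ be its Majorana ground state, and put $\langle O\rangle_0=\langle\Omega,O_1\Omega\rangle$. The operators $\alpha_i=a(\chi(h_1)\delta_i)$ annihilate $\Omega$, and $c_i=\sqrt2(\alpha_i+\alpha_i^*)$. Polynomial approximation of $\chi$ gives
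\[
\|\alpha_i-a_i\|\leqslant C_kr^{-k}\qquad\text{for }i\in B_{2r}(x)\,.
\]

Adjoin a second family of Majoranas $c_i'$ in the state $\Omega$, and set
\[
G=\sum_ig_i\,,\qquad g_i=\alpha_i^*\alpha_i'-\alpha_i'^*\alpha_i=-g_i^*\,.
\]
Conjugation by $e^{\tau G}$ rotates each pair $(c_i,c_i')$ through the angle $\tau$. So $O_\tau=e^{\tau G}O_1e^{-\tau G}$ remains supported in $B_r(x)$. Its expectation in $\Psi\otimes\Omega$ passes from $\langle\Psi,O_1\Psi\rangle$ at $\tau=0$ to $\langle O\rangle_0$ at $\tau=\pi/2$. The derivative is the expectation of $\sum_i[g_i,O_\tau]$.

For $i\in B_{2r}(x)$, use $\|g_i(\Psi\otimes\Omega)\|\leqslant\|\alpha_i\Psi\|$. For the other $i$, the decay of $\chi(h_1)$ gives $\|[g_i,O_\tau]\|\leqslant C_k\|O\|\,|i-x|^{-k}$. Since
\[
\sum_{i\in B_{2r}(x)}\|a_i\Psi\|\leqslant Cr^{25}\langle\Psi,\N_x\Psi\rangle^{1/2}\,,
\]
the lemma follows.
\end{proof}

For a spin operator $Y$, let $Y^{(r)}$ be its normalized partial trace onto $B_r(x)$, and put
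\[
\|Y\|_{x,k}=\|Y\|+\sup_{r\geqslant1}r^k\|Y-Y^{(r)}\|\,.
\]

\begin{lem}\label{l:rel}
Let $Y=Y^*$ commute with $P$. There is a real number $y$ such that $\|(Y-y)P\|\leqslant C_kL^{-k}\|Y\|_{x,k}$ for all $k$, and
\begin{equation}\label{e:rel}
|Y-y|\leqslant C\|Y\|_{x,25}\bigl(\N_x^{1/16}+L^{-12}\bigr)\,.
\end{equation}
\end{lem}

\begin{proof}
Take $y=\langle Y^{(r)}\rangle_0$ with $r=\lfloor L/20\rfloor$. Lemma~\ref{l:tqo} on the range of $P$ gives the first claim.

Normalize $\|Y\|_{x,25}=1$ and put $Z=Y-y$. Let $\Psi$ be a unit vector and $m=\langle\Psi,\N_x\Psi\rangle$. Apply Lemma~\ref{l:tqo} to $(Z^{(r)})^2$, once with $\Psi$ and once with a vector in the range of $P$. This gives
\[
\|Z\Psi\|^2\leqslant C\bigl(r^{25}m^{1/2}+r^{-25}\bigr)\,,\qquad 2\leqslant r\leqslant L/20\,.
\]
Choose $r=\lfloor\min\{m^{-1/100},L/20\}\rfloor$. Then
\[
\|Z\Psi\|^2\leqslant C(m^{1/4}+L^{-25})\,,
\]
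and this bound is trivial if the choice gives $r<2$.

Now decompose any vector as $\Psi=\Psi'+\sum_j\Psi_j$ by the spectrum of $\N_x$. Here $\Psi'$ belongs to $[0,L^{-100}]$, and $\Psi_j$ to the remaining part of $(2^{-j-1},2^{-j}]$, with $j\geqslant-C$. Then $\|Z\Psi'\|^2\leqslant CL^{-25}\|\Psi'\|^2$, and
\[
\sum_j\|Z\Psi_j\|\leqslant C\sum_j2^{-j/8}\|\Psi_j\|\leqslant C\langle\Psi,\N_x^{1/8}\Psi\rangle^{1/2}\,.
\]
Hence $Z^2\leqslant C(\N_x^{1/8}+L^{-25})$. Operator monotonicity of the square root yields \eqref{e:rel}.
\end{proof}

\noindent{\it Completion of the proof of Theorem \ref{t:stab}.}
We may take $0\leqslant s\leqslant1$. Suppose that the gap above the $\nu$ lowest eigenvalues of $H(s')=H+s'V$ is at least $\gamma/2$ for all $s'\in[0,s]$. We show that for small $s$ it is at least $3\gamma/4$ at $s'=s$.

We use the following standard consequences of Lieb--Robinson bounds \cite{BMNS,NSY}. Under this gap assumption there are unitaries with
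\[
P(s)=\U(s)P\,\U(s)^*\,,\qquad\U(0)=I\,,\qquad\U'=i\sum_x\mathcal D_x\,\U\,,\qquad\|\mathcal D_x\|_{x,k}\leqslant C_k\,.
\]
Conjugation by $\U(s)$ enlarges the support of an operator $O$ by $r$, up to an error $C_kr^{-k}\|O\|$ times the size of that support. Next fix a real Schwartz function $\mu$ with $\int\mu=1$, whose Fourier transform is supported in $(-\gamma/2,\gamma/2)$. Then
\[
\mathcal I_s(O)=\int\mu(\tau)\,e^{i\tau H(s)}Oe^{-i\tau H(s)}\,d\tau
\]
has the same locality property and commutes with $P(s)$. All constants are independent of $L$.

Write $H=\sum_xe_x$, where $e_x$ collects the terms attached to the cell $x$. Since $\mathcal I_s(H(s))=H(s)$,
\begin{equation}
\U(s)^*H(s)\,\U(s)=H+\sum_xY_x\,,\qquad
Y_x=\U(s)^*\mathcal I_s(e_x+sv_x)\,\U(s)-\mathcal I_0(e_x)\,.
\end{equation}
Each $Y_x$ is self-adjoint, commutes with $P$, and has $\|Y_x\|_{x,k}\leqslant C_k$ for all $k$. Duhamel's formula and the Lieb--Robinson bound give $\|Y_x\|\leqslant Cs$. The geometric mean of these two estimates yields $\|Y_x\|_{x,25}\leqslant Cs^{1/2}$.

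Let $y_x$ be the numbers from Lemma~\ref{l:rel}, and put
\[
H'=H+\sum_x(Y_x-y_x)-E_0\,.
\]
This operator commutes with $P$, and $\|H'P\|\leqslant C_kL^{-k}$ for every $k$. By Lemmas~\ref{l:N} and \ref{l:rel},
\[
H'\geqslant(1-Cs^{1/2})(H-E_0)-CL^{-10}\,.
\]
For $s\leqslant s_0$ and $L\geqslant L_1$, we thus have $H'\geqslant7\gamma/8$ on the range of $I-P$, and $\|H'P\|\leqslant\gamma/8$. So the gap is at least $3\gamma/4$.

The gap is continuous in $s$, and exceeds $\gamma/2$ at $s=0$ by Theorem~\ref{t:gap}. It therefore cannot reach $\gamma/2$ on $[0,s_0]$. The bound on $\|H'P\|$ gives the splitting of the low eigenvalues. Finally \eqref{e:tqo} follows from Lemma~\ref{l:tqo}, applied on the range of $P$ to the approximation of $\U(s)^*O\,\U(s)$ in a box of radius $\lfloor L/20\rfloor$.
\end{proof}

\end{document}
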